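\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\inwhich}[1]{\begin{center}{\em In Which}\\[2mm]
 \parbox{3.3in}{\small #1}\end{center}\medskip}

\begin{document}

\begin{center}
{\large\bf EVERY FIBERED POWER OF A PENCIL OF SURFACES\\
CAN HAVE DENSE RATIONAL POINTS\\ WHILE NO FIBER DOES}\\[3mm]
Claude. Autonomous unpublished manuscript
\end{center}

\addtocounter{section}{-1}
\section{INTRODUCTION}
\inwhich{A Pencil of Surfaces Is Written Down, and Uniformity Meets Its Limit.}

\noindent Varieties are defined over $\Q$ unless another field is named.

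\subsection{Statement}
Let $f(t)=t^6+7$ and $B=\A^1\setminus\{f=0\}$. For $\lambda\in B$, let $X_\lambda\to\PP^1$ be the smooth projective, relatively minimal genus one fibration, with parameter $t$, given by
$$f(t)\,y^2=f(t)^2x^4+21f(t)(t-\lambda)\,x^2+112(t-\lambda)^2 .$$
These surfaces have Kodaira dimension $1$ and form a smooth family $X\to B$.

\begin{thm}[Failure of correlation]\label{main}\
\begin{enumerate}
\item For every number field $K$ and every $\lambda\in B(K)$, the set $X_\lambda(K)$ lies in finitely many fibers of $X_\lambda\to\PP^1$. In particular it is not Zariski dense.
\item For every $n\geq1$, the rational points of the fibered power $X^n_B$ are Zariski dense.
\item Each $X_\lambda$ has an \'etale double cover dominating a curve of genus two. But over $\C$, a smooth projective model of $X^n_B$ is simply connected and dominates no positive dimensional variety of general type.
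\end{enumerate}
\end{thm}

Once more coefficients are allowed to vary, the fibers with a rational point can be prescribed at will. Let $\cB$ be the space of pairs $(f,g)$ of binary forms of degrees $6$ and $2$ with $fg$ squarefree. Define $X_{f,g}\to\PP^1$ by the same equation, with $g(t)$ in place of $t-\lambda$. Part (1) remains true for these surfaces.

\begin{thm}[Every finite set occurs]\label{exact}
Let $F\subset\PP^1(\Q)$ be any finite set. There is $(f,g)\in\cB(\Q)$ such that the smooth fibers of $X_{f,g}\to\PP^1$ containing a rational point are exactly the fibers over $F$. Each of them contains infinitely many rational points.
\end{thm}

Both theorems are unconditional.

\subsection{Main ingredients}
Each surface has six double fibers. As in Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{css1}, they force $f(t)$ to have even valuation at almost all primes whenever the fiber over $t$ has a point. Faltings's theorem then gives (1).

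The exceptional primes are those modulo which a double fiber collides with a fiber of type $I_0^*$, and they move with $\lambda$. Over $\C$, the same collision is responsible for (3). In arithmetic terms, it lets us remove the local obstructions on any number of suitable fibers at once.

We must then find global points on those fibers. Each is a $2$-isogeny covering for a quadratic twist of $X_0(49)$. By adding primes to the twist we make the Selmer groups as small as they can be while containing the class of the covering. The $2$-converse theorem of Burungale, Castella, Skinner and Tian then provides the point. This has to be done for many fibers with one choice of parameters. The Maynard--Tao theorem does it for the pencil, and the Green--Tao--Ziegler theorem does it for Theorem \ref{exact}.

\subsection{Arithmetic background and applications}
Abramovich's fibered power theorem \cite{ab} extends the correlation theorem of Caporaso, Harris and Mazur \cite{chm} to families of varieties of general type of any dimension. Combined with Lang's conjecture, it makes the rational points of a high fibered power nondense, so that the points of the fibers degenerate uniformly; see \cite{chm}, \cite{av}, \cite{pac}. Proofs of Lang's conjecture have recently been announced by OpenAI \cite{oai2} and by L. Alp\"oge and collaborators. We make no use of them.

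Varieties of general type are not the only ones whose rational points are nondense over every number field. The expected class is that of Campana's non-special varieties \cite{cam}, and it contains the $X_\lambda$. Theorem \ref{main} shows that neither the fibered power theorem nor its arithmetic consequence extends to this class.

Poonen \cite{po} asked how much uniformity holds in an \emph{arbitrary} family. His Question 1.4 asks whether the Zariski closure of the rational points of a fiber has a bounded number of irreducible components. His Question 1.5 asks the same about connected components of the real closure.

\begin{cor}\label{poonen}
Both questions have a negative answer for the pencil $X\to B$: the first over every number field, and the second over $\Q$.
\end{cor}

The dimensions are the smallest possible if Lang's conjecture holds, since both numbers are then bounded in families of curves (compare \cite[\S2]{po}).

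\subsection{Closest earlier work, and what is not proved}
OpenAI's solution of Hilbert's tenth problem over $\Q$ \cite{oai1} controls the parity of poles by an existential formula, whose witnesses come from descent and a $2$-converse theorem. Bhargava and Burungale \cite{bb} use points on quadratic twists with $x$-coordinate in a prescribed square class, and prove that $\Z$ is Diophantine in $\Q$. Proposition \ref{points} below is of the same kind.

The theorem of \cite{bb} already answers Poonen's two questions negatively over $\Q$, with auxiliary varieties of much larger dimension. What is new here is that the failure occurs in an explicit pencil of surfaces, that the fibers are degenerate over all number fields while all fibered powers have dense points, and that a single family of surfaces realizes every finite set.

The method of shrinking Selmer groups with auxiliary primes comes from \cite{css2} and \cite{mr}. It was combined with linear patterns of primes in \cite{kp} and \cite{abhs}, and the term ``silent prime'' is taken from the latter.

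These results are counterexamples, and they are narrower in scope than the theorem of \cite{ab} whose limits they mark. They do not settle Poonen's principal question \cite[Question 1.2]{po}, which concerns fibers with \emph{finitely many} rational points.

\section{PRELIMINARIES}
\inwhich{The Curves and Surfaces Are Described, and Four Theorems Are Borrowed.}

\subsection{The curves}
Let $k$ be a field of characteristic zero and $d\in k^\times$. The elliptic curves
$$E_d:\ y^2=x^3+21dx^2+112d^2x,\qquad E'_d:\ y^2=x^3-42dx^2-7d^2x$$
are $2$-isogenous. The curve $E_1$ is $X_0(49)$. It has conductor $49$ and complex multiplication by the integers of $\Q(\sqrt{-7})$.

The $x$-coordinate defines homomorphisms $\alpha$ and $\alpha'$ from $E_d(k)$ and $E'_d(k)$ to $k^\times/k^{\times2}$, with the conventions $\alpha(0,0)=7$ and $\alpha'(0,0)=-7$. For $A\in k^\times$, let $C(A,d)$ be the smooth projective genus one curve with affine equation
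$$Ay^2=A^2x^4+21Ad\,x^2+112d^2 .$$
Up to isomorphism it depends only on the square classes of $A$ and $d$. We use the following standard facts about descent by $2$-isogeny; see \cite[X.4]{sil}, and \cite{cas} for the duality.
\begin{itemize}
\item $C(A,d)$ is a torsor under $E'_d$. It has a $k$-point if and only if $A\in\alpha(E_d(k))$.
\item If $k$ is a local field, the images of $\alpha$ and $\alpha'$ are exact orthogonal complements for the Hilbert symbol.
\item If $k=\Q$ and $r$ is the rank of $E_d(\Q)$, then
\begin{equation}\label{rank}
\#\alpha(E_d(\Q))\cdot\#\alpha'(E'_d(\Q))=2^{r+2}.
\end{equation}
\end{itemize}

\begin{lem}\label{even}
Let $v$ be a discrete valuation of $k$ with $v(14)=0$ and $v(d)$ even. Then every class in the image of $\alpha$ or $\alpha'$ has even valuation.
\end{lem}

\noindent{\bf Proof.} We may assume $v(d)=0$. Both equations then have the form $y^2=x(x^2+ax+b)$, with $a$ integral and $b$ a unit. If $v(x)>0$, then $v(x)=2v(y)$. If $v(x)<0$, then $3v(x)=2v(y)$. The classes $\pm7$ are units. \qed

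\subsection{The surfaces}\label{surfaces}
For $(f,g)\in\cB$, let $\Gamma$ be the fiber product of the double covers $u^2=f$ and $v^2=g$ of $\PP^1$. It is a smooth curve. Write $C=C(1,1)$ as $\eta^2=\xi^4+21\xi^2+112$. Two commuting involutions act on $\Gamma\times C$:
$$\sigma(u,v,\xi,\eta)=(-u,v,-\xi,-\eta),\qquad \tau(u,v,\xi,\eta)=(u,-v,-\xi,\eta).$$
The involution $\sigma$ has no fixed point on $C$, the involution $\sigma\tau$ has none on $\Gamma$, and $\tau$ has sixteen on $\Gamma\times C$. So the quotient by $\langle\sigma,\tau\rangle$ has eight nodes, and blowing them up gives $X_{f,g}$. Indeed, the invariant functions $x=\xi v/u$ and $y=\eta g/u$ satisfy its equation. The construction can be made over all of $\cB$, and yields a smooth projective family.

The fiber of $X_{f,g}\to\PP^1$ over $t$ is $C(f(t),g(t))$ when $f(t)g(t)\neq0$. There are double fibers over the six zeros of $f$, and fibers of type $I_0^*$ over the two zeros of $g$. By the canonical bundle formula, the canonical class is numerically $-2+1+6/2=2$ times a fiber, so the Kodaira dimension is $1$. The resolved quotient by $\tau$ alone is an \'etale double cover of $X_{f,g}$, and it maps onto the genus two curve $u^2=f$.

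When $g$ is written as a polynomial of degree one in $t$, its second zero is at infinity.

\subsection{Quoted results}

\begin{thm}[Cassels \cite{cas}; see also \cite{dd}]\label{cassels}
Let $E/\Q$ have a rational $2$-isogeny. Let $s$ and $s'$ be the $\mathbb F_2$-dimensions of the Selmer groups of this isogeny and its dual. Then the $\Z_2$-corank of $\Sel_{2^\infty}(E/\Q)$ is at most $s+s'-2$, and is congruent to $s+s'$ modulo $2$.
\end{thm}

\begin{thm}[{\cite[Theorem A]{bcst}}]\label{converse}
Let $E/\Q$ have complex multiplication by an imaginary quadratic field whose different exactly divides the conductor of the Hecke character of $E$. Let $p$ be a prime of good ordinary reduction; $p=2$ is allowed. If $\Sel_{p^\infty}(E/\Q)$ has $\Z_p$-corank one, then $E(\Q)$ has rank one.
\end{thm}

This applies with $p=2$ to $E_d$ whenever $d\equiv1\pmod 4$ is squarefree and prime to $7$. The reduction at $2$ is then good, it is ordinary because $2$ splits in $\Q(\sqrt{-7})$, and the Hecke character has conductor $(d\sqrt{-7})$.

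\begin{thm}[Maynard--Tao \cite{may}, as stated in \cite{bft}]\label{maynard}
For every $n$ there is $k$ with the following property. Let $\ell_1,\dots,\ell_k\in\Z[z]$ be pairwise non-proportional polynomials of degree one with positive leading coefficients. Suppose that no prime divides all the values of $\prod\ell_j$. Then for infinitely many positive integers $z$, at least $n$ of the numbers $\ell_j(z)$ are prime.
\end{thm}

\begin{thm}[Green--Tao--Ziegler, in the form {\cite[Proposition 1.2]{hsw}}]\label{gtz}
Let $S$ be a finite set of primes, $\Z_S=\Z[S^{-1}]$, and let $a_1,\dots,a_r\in\Z_S$ be distinct. Fix $M>0$, and a target $(\lambda_p,\mu_p)\in\Q_p^2$ for each $p\in S$. There is $(\lambda,\mu)\in\Z_S^2$, arbitrarily close to all the targets, such that $\lambda>M\mu>0$ and
$$\lambda-a_i\mu=u_iq_i\qquad(1\le i\le r),$$
where $u_i\in\Z_S^\times$ and the $q_i$ are distinct primes outside $S$.
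\end{thm}

\section{DOUBLE FIBERS}
\inwhich{Double Fibers Keep the Points of Each Surface Scarce, and Lose Their Power When They Collide with Other Fibers.}

\begin{prp}\label{finite}
Let $K$ be a number field and $(f,g)\in\cB(K)$. Only finitely many fibers of $X_{f,g}\to\PP^1$ contain a $K$-point.
\end{prp}

\noindent{\bf Proof.} Let $S$ be a finite set of places outside which $14$ and the resultant of $f$ and $g$ are units, and the coefficients of $f$ and $g$ are integral. Suppose that the smooth fiber over $t$ has a $K$-point. Given $v\notin S$, choose homogeneous coordinates for $t$ that are primitive at $v$. Then one of $f(t)$ and $g(t)$ is a unit at $v$. In either case $v(f(t))$ is even, by Lemma \ref{even}.

Hence $f(t)$ lies in a finite set of square classes $\delta$. Each curve $\delta u^2=f$ has genus two, and so has finitely many $K$-points \cite{fal}. \qed

\medskip
In the next statement, $X\to B$ is the pencil of the introduction.

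\begin{prp}\label{simply}
Let $Y$ be a smooth projective model of $X^n_B$ over $\C$. Then $Y$ is simply connected, and dominates no positive dimensional variety of general type.
\end{prp}

\noindent{\bf Proof.} We may assume that $Y$ contains $X^n_B$. In $\A^{n+1}$, with coordinates $\lambda,t_1,\dots,t_n$, let $U$ be the complement of the hyperplanes
$$\lambda=\varepsilon,\qquad t_j=\varepsilon,\qquad t_j=\lambda,$$
where $\varepsilon$ runs over the roots of $f$. The part $V$ of $X^n_B$ lying over $U$ is smooth and proper over $U$. Its fibers are products of $n$ curves of genus one.

A variety of general type is not covered by positive dimensional images of abelian varieties. So a dominant map from $Y$ to such a variety factors through $U$, and its target is a point.

The map $\pi_1(V)\to\pi_1(Y)$ is onto. A loop in a smooth fiber of $X_\lambda\to\PP^1$ is contractible in $X_\lambda$, since it can be moved into a neighborhood retracting onto a fiber of type $I_0^*$. Therefore $\pi_1(Y)$ is a quotient of $\pi_1(U)$. It remains to kill the meridians of the hyperplanes, which normally generate $\pi_1(U)$.

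Consider a small disc in $\A^{n+1}$, with coordinate $s$, lying in $U$ except at its center. Suppose the punctured disc has a lift to $V$ that is meromorphic at $s=0$. The lift extends to a disc in $Y$, so the boundary loop dies in $\pi_1(Y)$. Over the field of convergent Laurent series in $s$, the curve $C(A,d)$ has a point if $A$ has even order. It also has one if $d$ has odd order, because $E_d$ then has a $2$-torsion point whose $x$-coordinate has odd order.

The first case kills the meridians of $\lambda=\varepsilon$ and $t_j=\lambda$. Now take the disc $t_j=\varepsilon+s$, $\lambda=\varepsilon+2s$, with the other coordinates fixed and general. Here $t_j-\lambda$ has odd order, so this disc lifts too. Its boundary is a product of meridians of the three hyperplanes $\lambda=\varepsilon$, $t_j=\lambda$ and $t_j=\varepsilon$. The first two have been killed, and therefore so has the third. \qed

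\section{SELMER GROUPS}
\inwhich{Primes Are Sorted into Four Kinds, and a Given Covering Is Made to Have a Point.}

\subsection{Local conditions}
For a place $v$ of $\Q$, put $H_v=\Q_v^\times/\Q_v^{\times2}$. Let $U_p\subset H_p$ be the subgroup of unit classes. Write $L_v(d)\subset H_v$ for the image of $\alpha$ on $E_d(\Q_v)$.

We sort the primes $p\nmid14$ as follows. Recall that $p$ is a square modulo $7$ exactly when $-7$ is a square modulo $p$.
$$\begin{array}{l|c|c|c}
\text{kind}& -7\bmod p & p \bmod 4 & 7\bmod p\\ \hline
\textbf{split}&\text{square}&1&\text{square}\\
\textbf{free}&\text{square}&3&\text{nonsquare}\\
\textbf{strict}&\text{nonsquare}&3&\text{square}\\
\textbf{silent}&\text{nonsquare}&1&\text{nonsquare}
\end{array}$$
For a split prime $p$, the two roots of $T^2+21T+112$ lie in $\Z_p^\times$ and have the same square class. We call this class $e_p$.

\begin{lem}\label{local}\
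\begin{enumerate}
\item $L_\infty(d)=1$. If $d$ is a square in $\Q_2$, then $L_2(d)=U_2$, of dimension $2$. If $d$ is a square in $\Q_7$, then $L_7(d)=\langle7\rangle$.
\item If $p\nmid14$ and $v_p(d)$ is even, then $L_p(d)=U_p$.
\item If $p\nmid 14$ and $v_p(d)$ is odd, then $L_p(d)$ equals $\langle de_p\rangle$, $H_p$, $1$ or $U_p$, according as $p$ is split, free, strict or silent.
\end{enumerate}
\end{lem}

\noindent{\bf Proof.} (1) The quadratic $x^2+21dx+112d^2$ is positive on $\mathbb R$, so real points have $x\ge0$. At $2$ and $7$ we may take $d=1$.

The group $H_7$ has dimension two. Since $7\in L_7$ and $-7\in L_7^\perp$, we get $L_7=\langle 7\rangle$.

The polynomial $T^2+21T+112$ has a root in $\Z_2$ congruent to $3$ modulo $8$. So $L_2$ contains $3$ and $7$, which generate $U_2$. The curve $E'_1$ has a $\Q_2$-point with $x=5$, because $5(25-210-7)=-15\cdot64$ is a $2$-adic square. Hence $L_2\subset5^\perp=U_2$.

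(2) By Lemma \ref{even}, both $L_p$ and $L_p^\perp$ lie in $U_p$, and $U_p$ is its own complement.

(3) Inertia acts on $E_d[4]$ through $-1$, so $E_d(\Q_p)$ has no point of order four. As $p$ is odd, $E_d(\Q_p)/2E_d(\Q_p)$ is therefore generated by $2$-torsion points. Thus $L_p(d)$ is generated by $7$ and by the classes $de$, where $e$ runs over the roots in $\Q_p$ of $T^2+21T+112$. This polynomial has discriminant $-7$, and the four cases follow from the table. \qed

\subsection{Producing points}
Consider a collection of subgroups $L_v\subset H_v$ with $L_p=U_p$ for almost all $p$. Let $\Sel\subset\Q^\times/\Q^{\times2}$ consist of the classes lying in every $L_v$. Let $\Sel^*$ consist of those lying in every $L_v^\perp$. The Greenberg--Wiles formula \cite[8.7.9]{nsw} reads
\begin{equation}\label{gw}
\dim\Sel-\dim\Sel^*=\sum_v(\dim L_v-1).
\end{equation}
For $L_v=L_v(d)$, these are the two isogeny Selmer groups of $E_d$. They contain $\alpha(E_d(\Q))$ and $\alpha'(E'_d(\Q))$, respectively.

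\begin{prp}\label{points}
Let $A>1$ be a squarefree integer whose prime factors are all split or free, and let $\Omega$ be a finite set of primes. There is a negative squarefree multiple $\delta$ of $A$, prime to $14$, such that $\delta/A$ has no prime factor in $\Omega$ and the following holds.

Let $q\nmid\delta$ be a prime, and put $d=\delta q$. Suppose that $d\equiv1\pmod{56}$, and that $de_p=A$ in $H_p$ for every split prime $p\mid A$. Then $C(A,d)$ has infinitely many rational points.
\end{prp}

\noindent{\bf Proof.} We consider positive squarefree multiples $N$ of $A$ such that every prime factor of $N/A$ lies outside $\Omega$ and is either free, or strict with $A$ a square modulo it. To such an $N$ we attach the local conditions
$$L_\infty=1,\qquad L_2=U_2,\qquad L_7=\langle7\rangle,\qquad L_p=U_p\ \text{ for }p\nmid14N.$$
For $p\mid N$ we put $L_p=\langle A\rangle$, $H_p$ or $1$, according as $p$ is split, free or strict. Write $\Sel(N)$ and $\Sel^*(N)$ for the resulting groups.

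Checking each place with the table gives
$$\langle A,7\rangle\subset\Sel(N),\qquad -7\in\Sel^*(N).$$
At $7$ we use that every prime factor of $A$ is a square modulo $7$. The places $\infty,2,7$ contribute $-1+1+0=0$ to (\ref{gw}). Therefore
\begin{equation}\label{count}
\dim\Sel(N)-\dim\Sel^*(N)=\#\{\text{free }p\mid N\}-\#\{\text{strict }p\mid N\}.
\end{equation}

Start with $N=A$. Suppose that $a\in\Sel(N)$ is not in $\langle A,7\rangle$. Since $a$, $A$ and $7$ are positive, $-1$ and $a$ are independent modulo $\langle A,7\rangle$. By Dirichlet's theorem there is a prime $p\nmid 14N$ outside $\Omega$ at which $A$ and $7$ are squares, while $-1$ and $a$ are not. This prime is strict, and $\Sel(Np)$ is a subgroup of $\Sel(N)$ not containing $a$. Repeating the step, we reach $\Sel(N)=\langle A,7\rangle$.

Next suppose that $a\in\Sel^*(N)$ is not in $\langle-7\rangle$. Both $-1$ and $a$ are nontrivial modulo $\langle-7\rangle$. So there is a prime $p\nmid 14N$ outside $\Omega$ at which $-7$ is a square, while $-1$ and $a$ are not. This prime is free. The group $\Sel^*(Np)$ has index two in $\Sel^*(N)$, and $\Sel(Np)$ contains $\Sel(N)$. By (\ref{count}), $\Sel(Np)=\Sel(N)$. Repeating the step, we reach
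$$\Sel(N)=\langle A,7\rangle,\qquad \Sel^*(N)=\langle-7\rangle .$$

The left side of (\ref{count}) is now $1$. So $N$ has an odd number of prime factors congruent to $3$ modulo $4$, and $-N\equiv1\pmod4$. Let $\delta=-N$ if this is a nonsquare modulo $7$. Otherwise, let $\delta$ be $-N$ times a silent prime outside $\Omega$. In both cases $\delta\equiv1\pmod4$, and $\delta$ is a nonsquare modulo $7$.

Let $d=\delta q$ be as in the statement. Since $d\equiv1\pmod{56}$, the prime $q$ is silent, and $d$ is a square in $\Q_2$ and $\Q_7$. By Lemma \ref{local}, the groups $L_v(d)$ are exactly the local conditions attached to $N$. The isogeny Selmer groups of $E_d$ therefore have dimensions $2$ and $1$.

By Theorem \ref{cassels}, the $2^\infty$-Selmer corank of $E_d$ is one. By Theorem \ref{converse}, $E_d(\Q)$ has rank one. The product in (\ref{rank}) is then $8$, which forces $\alpha(E_d(\Q))=\langle A,7\rangle$. So $C(A,d)$ has a rational point. It is thus isomorphic to $E'_d$, which has rank one. \qed

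\section{PROOF OF THE THEOREMS}
\inwhich{Many Fibers Acquire Points at Once, and Then the Unwanted Ones Are Sent Away.}

\subsection{The pencil}
Part (1) of Theorem \ref{main} is Proposition \ref{finite}. Part (3) follows from \S\ref{surfaces} and Proposition \ref{simply}. We prove (2). Here $f(t)=t^6+7$.

Fix $n$ and a proper closed subset $Z$ of the irreducible variety $X^n_B$. There is a nonzero polynomial $\Phi(\lambda,t_1,\dots,t_n)$ such that, wherever $\Phi\neq0$, the fiber of $X^n_B\to B\times(\PP^1)^n$ is the product of smooth curves
$$\prod_{j=1}^n C\bigl(f(t_j),\,t_j-\lambda\bigr)$$
and is not contained in $Z$. It is enough to find a rational point with $\Phi\ne0$ at which all $n$ curves have infinitely many rational points.

Take $k\geq n$ as in Theorem \ref{maynard}. Choose distinct integers $t_1,\dots,t_k$, one after another, so that:
\begin{itemize}
\item $t_j\equiv1\pmod7$;
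\item $t_j$ is divisible by $8$, by every prime $p\le k$ other than $7$, and by every prime dividing $f(t_i)$ for some $i<j$.
\end{itemize}
There are infinitely many choices at each stage. So we can also arrange that substituting any $n$ of the $t_j$ into $\Phi$, in any order, leaves a nonzero polynomial in $\lambda$.

The numbers $f(t_j)$ are prime to $14$ and pairwise coprime. In particular, a prime dividing $f(t_j)$ does not divide $t_i-t_j$ for $i\neq j$. Such a prime is split or free, since $-7\equiv t_j^6$ is a square modulo it. Let $A_j$ be the squarefree part of $f(t_j)$. We have $A_j>1$, because $f(t_j)\equiv7\pmod8$.

Apply Proposition \ref{points} to $A_1,\dots,A_k$ in turn, enlarging $\Omega$ each time. We obtain pairwise coprime $\delta_1,\dots,\delta_k$ such that no prime factor of $\delta_j$ divides $t_i-t_j$ for $i\ne j$. Put $W=56\prod\delta_j^2$. By the Chinese remainder theorem, there is a class $\lambda_0$ modulo $W$ such that every integer $\lambda$ in it satisfies, for all $j$:
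\begin{itemize}
\item $t_j-\lambda\equiv1\pmod{56}$;
\item $v_p(t_j-\lambda)=1$ for every $p\mid\delta_j$;
\item $(t_j-\lambda)e_p=A_j$ in $H_p$ for every split $p\mid A_j$.
\end{itemize}
The first condition is consistent because all the $t_j$ are congruent modulo $56$.

Put $\lambda=\lambda_0+Wz$ and $\ell_j(z)=(t_j-\lambda)/\delta_j$. These polynomials have integer coefficients and positive leading coefficients, and they are pairwise non-proportional. No prime $p$ divides all the values of their product:
\begin{itemize}
\item If $p\mid W$, each $\ell_j$ is a nonzero constant modulo $p$.
\item If $p\nmid W$ and $p\le k$, all the $t_j$ vanish modulo $p$, so only one class of $z$ is excluded.
\item If $p\nmid W$ and $p>k$, at most $k$ classes are excluded.
\end{itemize}

By Theorem \ref{maynard}, some fixed $n$ of the $\ell_j(z)$ are simultaneously prime for infinitely many $z$. Take such a $z$ large enough that these primes do not divide $W$ and that $\Phi$ does not vanish at the corresponding point. Proposition \ref{points} now applies to each of these $n$ indices, with $d=t_j-\lambda$. This proves (2). \qed

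\medskip
\noindent{\bf Proof of Corollary \ref{poonen}.} We have just found $\lambda\in B(\Q)$ for which at least $n$ smooth fibers of $X_\lambda\to\PP^1$ have infinitely many rational points. By Proposition \ref{finite}, $X_\lambda(K)$ lies in finitely many fibers for every number field $K$. So each of our $n$ fibers is an irreducible component of the Zariski closure of $X_\lambda(K)$.

For the same reason, the real closure of $X_\lambda(\Q)$ has at least $n$ connected components. Their number is finite, because the points lie on finitely many curves. \qed

\subsection{Prescribing the fibers}
We prove Theorem \ref{exact}. After a change of coordinate on $\PP^1$, we may assume $F\subset\Z$.

\medskip
\noindent\emph{Step 1: the form $f$.}
Apply Theorem \ref{gtz} six times to the elements of $F$, with $M$ large. The $i$-th time, let $S$ consist of $2$, $7$ and the primes produced so far. Use the target $(3,4i)$ at $2$, and the target $(1,0)$ at the other primes of $S$. We obtain positive integers $\lambda_i,\mu_i$ for $1\le i\le 6$ such that:
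\begin{itemize}
\item the numbers $\varepsilon_i=\lambda_i/\mu_i$ are distinct;
\item the numbers $\lambda_i-\mu_it$, for $1\le i\le6$ and $t\in F$, are distinct free primes.
\end{itemize}
Put $f_0(t)=\prod_i(\lambda_i-\mu_it)$.

We claim that for all but finitely many primes $c$,
\begin{equation}\label{notrivial}
cf_0(t)\notin\Q^{\times2}\cup7\,\Q^{\times2}\qquad\text{for all }t\in\Q.
\end{equation}
Let $T$ consist of $7$ and the primes dividing some $\lambda_i\mu_j-\lambda_j\mu_i$ with $i\neq j$. Suppose that (\ref{notrivial}) fails for a prime $c\notin T$ at $t=a/b$, written in lowest terms. A prime outside $T$ divides at most one of the six integers $\lambda_ib-\mu_ia$. So five of them have even valuation at every prime outside $T$, and hence lie in finitely many square classes.

Taking square roots of their ratios, we see that $t$ lifts to a rational point on one of finitely many $(\Z/2)^4$-covers of $\PP^1$ branched at five points. These covers have genus five. By Faltings's theorem there are finitely many such $t$, and each determines $c$. This proves the claim.

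Fix a free prime $c$ that satisfies (\ref{notrivial}) and divides no $f_0(t)$ with $t\in F$. Put $f=cf_0$. Let $S_0$ consist of $2$, $7$, $c$, and the primes dividing some $\mu_i$ or some $f(t)$ with $t\in F$. Define
$$F'=\{t\in\Q:\ f(t)\ne0,\ \ v_p(f(t))\text{ is even for all }p\notin S_0\}.$$
This set contains $F$. It is finite, again by Faltings's theorem.

\medskip
\noindent\emph{Step 2: auxiliary primes.}
Let $\Omega\supset S_0$ be a finite set of primes outside which the elements of $F'\cup\{\varepsilon_1,\dots,\varepsilon_6\}$ are integral and pairwise incongruent.

For $t\in F$, let $\delta_t$ be the integer given by Proposition \ref{points} for $A=f(t)$. For $t\in F'\setminus F$, choose a strict prime $r_t$ at which $f(t)$ is a nonsquare. Such primes exist because $-1$ and $f(t)$ are both nontrivial modulo $\langle7\rangle$, by (\ref{notrivial}).

Call the $r_t$ and the prime factors of the numbers $\delta_t/f(t)$ the \emph{auxiliary primes}. We take them all distinct and outside $\Omega$. Let $S$ be the union of $S_0$ and the set of auxiliary primes.

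\medskip
\noindent\emph{Step 3: the form $g$.}
Apply Theorem \ref{gtz} to the elements of $F\cup\{\varepsilon_1,\dots,\varepsilon_6\}$, with $M$ larger than all of them, and with the following targets:
$$\begin{array}{l|l}
p\in S&(\lambda_p,\mu_p)\\ \hline
p=2,\ 7&(-1,0)\\
p=c&(c,0)\\
p\mid\delta_t/c,\ \ t\in F&(t+p,1)\\
p=r_t,\ \ t\in F'\setminus F&(t+p,1)\\
\text{all other }p\in S&(1,0)
\end{array}$$
The rows do not overlap, since the numbers $\delta_t/c$ are pairwise coprime. The resulting $\lambda$ and $\mu$ are integers. Put $g(t)=\mu t-\lambda$. Then $(f,g)\in\cB(\Q)$, and if the approximations are close enough, the following three statements hold.

\smallskip
(a) \emph{For $t\in F$ we have $g(t)=\delta_tq_t\equiv1\pmod{56}$, where $q_t$ is a prime outside $S$.}
The valuations of $g(t)$ at the primes of $S$ are read from the table. We use here that a prime dividing $\delta_{t'}/c$, for another $t'\in F$, does not divide $t-t'$. For an auxiliary prime this follows from the choice of $\Omega$. For a prime factor of $f_0(t')$ it follows because $f_0(t)$ and $f_0(t')$ are coprime.

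\smallskip
(b) \emph{For $t\in F'\setminus F$ we have $v_{r_t}(g(t))=1$.} This is immediate from the table.

\smallskip
(c) \emph{If $p\notin S_0$ and $v_p(g(\varepsilon_i))\neq0$, then $p$ is strict or silent.}
Write $\lambda-\varepsilon_i\mu=u_iq_i$ as in Theorem \ref{gtz}, so that $u_i>0$. This number is a unit at $2$, at $7$, at the auxiliary primes, and at the primes in the last row of the table. So $u_i$ is a product of powers of $c$ and of prime factors of the numbers $f_0(t)$, $t\in F$. All of these primes lie in $S_0$ and are squares modulo $7$. Since $\lambda-\varepsilon_i\mu\equiv-1\pmod7$, the prime $q_i$ is a nonsquare modulo $7$, which proves (c).

\medskip
\noindent\emph{Step 4: conclusion.}
For $t\in F$, the number $f(t)$ has no split prime factor. By (a) and Proposition \ref{points}, the fiber over $t$ has infinitely many rational points.

Conversely, suppose that the smooth fiber over $t$ has a rational point. Then $t\neq\infty$, and $f(t)\in L_p(g(t))$ for every $p$. We show first that $t\in F'$.

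Suppose that $v_p(f(t))$ is odd for some $p\notin S_0$. The polynomial $f$ has even degree, integer coefficients, and a leading coefficient prime to $p$. So $t$ is $p$-integral and is congruent to some $\varepsilon_i$ modulo $p$. By Lemma \ref{local}, $v_p(g(t))$ is odd and $p$ is split or free. But then $g(\varepsilon_i)\equiv g(t)\equiv0\pmod p$, contrary to (c). Hence $t\in F'$.

If $t$ were not in $F$, then (b) and Lemma \ref{local} would give $L_{r_t}(g(t))=1$. This is impossible, because $f(t)$ is a nonsquare at $r_t$. Therefore $t\in F$. \qed

\end{document}
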